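\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The critical SIS epidemic\\ on very sparse Erd\H{o}s--R\'enyi networks}
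\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stochastic SIS epidemic, or contact process, on the Erd\H{o}s--R\'enyi graph with $n$ vertices and fixed mean degree $d$, and we describe its phase transition for every $d$ larger than an absolute constant. The transition takes place in a window of width $n^{-1/2}$ around the survival threshold of the Poisson Galton--Watson tree. In this window the number of infected individuals, with time and size divided by $\sqrt n$, converges to a logistic Feller diffusion, and the rescaled extinction time converges to its absorption time. The network does not average out: the growth rate of the diffusion contains a non-degenerate Gaussian term determined by the graph. The proof rests on a bound for the rare regions which trap the infection, and on a regeneration argument which needs neither symmetry nor bounded degrees.
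\end{abstract}

\section{Introduction}

We study a disease without immunity in a population of $n$ individuals, whose contacts are the edges of an Erd\H{o}s--R\'enyi graph with mean degree $d$. An infected individual recovers at rate $1$ and infects each susceptible neighbor at rate $\lambda$. When $d$ tends to infinity with $n$ and $\lambda d$ is fixed, Delmas, Frasca, Garin, Tran, Velleret and Zitt \cite{DFG} proved, as a particular case of their theorem on graphons, that the infected proportion follows the logistic equation $\dot u=\lambda d\,u(1-u)-u$. They left open the \emph{very sparse} case where $d$ is fixed, and their simulations show that the equation is then inaccurate. The main question asked of such a model is whether the disease persists. In this paper we determine, for very sparse networks, how the change from extinction to persistence takes place.

More precisely, let $\lambda_c=\lambda_c(d)$ be the survival threshold of the epidemic on the Galton--Watson tree with Poisson($d$) offspring. Let $\xi_t$ be the set of infected individuals at time $t$, everybody being infected at time $0$. Our main result, Theorem~\ref{theo:main}, holds for all $d\ge d_0$ and has three parts.
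\begin{enumerate}[a)]
\item \textbf{Critical window.} The extinction time is of order $\sqrt n$ if $\lambda-\lambda_c=O(n^{-1/2})$. It is much smaller below this window and much larger above it.
\item \textbf{Scaling limit.} If $\lambda=\lambda_c+a/\sqrt n$, then $n^{-1/2}|\xi_{t\sqrt n}|$ converges, jointly with the rescaled extinction time, to the solution of:
\begin{equation}\label{eq:intro}
dX_t=\big((\kappa a+\rho Z)\,X_t-b\,X_t^2\big)\,dt+\sigma\sqrt{X_t}\,dW_t,\qquad X_0=\infty,
\end{equation}
where $W$ is a Brownian motion and $\kappa,\rho,b,\sigma$ are positive constants depending only on $d$.
\item \textbf{Persistent disorder.} The variable $Z$ is standard Gaussian and is the limit of a function of the graph. Two networks sampled from the same model therefore have different limiting dynamics.
\end{enumerate}

The main difficulty comes from the fluctuations of the degrees. For every $\lambda>0$ the graph contains clusters of high-degree vertices where the epidemic is locally supercritical. They keep the infection alive for a time which is a power of $n$, see \cite{NS}, and a comparison with a branching random walk diverges on them. Moreover $\lambda_c$ is not explicit, while the growth rate of the epidemic has to be known up to $o(n^{-1/2})$.

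\paragraph{Related work.}
On the complete graph, the logistic Feller limit is due to Dolgoarshinnykh and Lalley \cite{DL}, and the convergence of the extinction time to Foxall \cite{Fox}. These are the closest earlier results. There the number of infected individuals is itself a Markov chain. For SIR epidemics and for the components of the Erd\H{o}s--R\'enyi graph, the critical window was described by Martin-L\"of \cite{ML} and Aldous \cite{Ald}.

For SIS epidemics on very sparse graphs, the published results that we know of concern bounded time intervals \cite{GR} or do not reach the critical point. Mourrat and Valesin \cite{MV} and Lalley and Su \cite{LS} treated random regular graphs off criticality. For Erd\H{o}s--R\'enyi graphs and configuration models, Bhamidi, Nam, Nguyen and Sly \cite{BNNS} proved that a phase of fast extinction exists. Nam, Nguyen and Sly \cite{NNS} proved that $d\lambda_c(d)\to1$ as $d\to\infty$, and that the extinction time is exponential in $n$ for fixed $\lambda>\lambda_c$. It is subexponential for fixed $\lambda<\lambda_c$ by Jahnel, L\"uchtrath and M\"onch \cite{JLM}. In the physics literature, see \cite{HHP} for predictions on finite-size scaling and \cite{MJCO} for the effect of rare regions.

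Our bound on rare regions, Lemma~\ref{lem:green}, builds on the product formula for excursion times of \cite{BNNS}, and on the idea of Nguyen and Sly \cite{NS} of discarding infections which have no consequence. Those works bound the time until global extinction, so they require a subcritical epidemic. We bound the time until the last return instead. Lemma~\ref{lem:tree}(i) adapts an argument of Morrow, Schinazi and Zhang \cite{MSZ}, and Proposition~\ref{prop:memory} is a version of Doeblin's argument.

\paragraph{Outline.}
Section~\ref{sec:model} defines the model and states the results. The proof is in Section~\ref{sec:proof}. We first obtain bounds which are sharp up to a small power of $n$, and deduce that the epidemic forgets its initial state with an error of almost $1/n$. We then identify the constants, and compute the drift and the variance of the limit. Section~\ref{sec:summary} is a summary. The estimates on the network are proved in Appendices~\ref{app:network} and~\ref{app:local}.

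\section{Definition of the model and of the limiting diffusion}\label{sec:model}

\subsection{Notation}

Let $G$ be the random graph on $[n]=\{1,\dots,n\}$ in which each pair is an edge with probability $d/n$, independently. Let $V$ be its largest component. We write $\PP,\EE$ for the law of the graph, and $\bP,\bE$ for the law of the epidemic given the graph. We write $\PP^\lambda,\EE^\lambda$ for the joint law of the Poisson($d$) Galton--Watson tree and of the epidemic with rate $\lambda$ started from its root. An event holds \emph{whp} if its probability tends to $1$.

A \emph{set function} is a real function $F$ of subsets of $[n]$ with $F(\emptyset)=0$. We put:
\[
F(y)=F(\{y\}),\qquad \ov F=\frac1n\sum_{y\in V}F(y),\qquad \nabla_wF(A)=F(A\cup\{w\})-F(A).
\]
The letter $C$ denotes absolute constants, while the constants in $O(\cdot)$ may depend on $d$ and $a$. A quantity is \emph{negligible} if it is smaller than every negative power of $n$.

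\subsection{Individual-based model}

We use the graphical representation, see \cite[Section I.1]{Lig}. The time line of each vertex carries recovery marks at rate $1$, and arrows towards each neighbor at rate $\lambda$. An infection path moves up the time lines, avoids the recovery marks, and may follow arrows. The \emph{cluster} of a space-time set consists of the points reached from it by such paths. We denote by $\xi^A_t$ the section at time $t$ of the cluster of $A\times\{0\}$. Let $P_t$ and $\cL$ be the semigroup and the generator of this process, and:
\[
p_t(x,y)=\bP(y\in\xi^x_t),\qquad H_t(A)=\bE|\xi^A_t|,\qquad \chi_t=1+\max_x\int_0^tH_u(x)\,du .
\]
The process is additive, that is $\xi^{A\cup B}_t=\xi^A_t\cup\xi^B_t$, and so $p_{t+u}\le p_tp_u$ entrywise. It is self-dual, that is $\bP(\xi^A_t\cap B\ne\emptyset)$ is symmetric in $(A,B)$. Increasing functions of $\xi^A_t$ are positively correlated, by Harris' inequality.

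Given a cluster and the marks and arrows issued from it, the marks and arrows elsewhere are still Poisson. A path which ends outside a cluster cannot meet it. Hence, for every event $E$ determined by the cluster of $(x,0)$:
\begin{equation}\label{eq:cluster}
\bP\big(E,\ y\in\xi^A_t\setminus\xi^x_t\big)\le\bP(E)\,\bP(y\in\xi^A_t).
\end{equation}

Finally, let $\lambda_c=\inf\{\lambda:\PP^\lambda(\xi_t\neq\emptyset\text{ for all }t)>0\}$. Since $d\lambda_c\to1$ by \cite{NNS}, for large $d$ it is an interior point of the interval $\Lambda=[1/(2d),2/d]$.

\subsection{Convergence towards a logistic Feller diffusion}

Fix $b,\sigma>0$. For $\alpha\in\mathbb R$, consider the equation:
\begin{equation}\label{eq:sde}
dX_t=(\alpha X_t-bX_t^2)\,dt+\sigma\sqrt{X_t}\,dW_t .
\end{equation}
As $X_0\to\infty$, its solutions increase to a process which is finite and continuous on $(0,\infty)$ and is absorbed at $0$ at a finite time $\tau$, see \cite{Lam}. Let $\mathcal Q(\alpha)$ be the law of $(X,\tau)$ for this process started from infinity.

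For the epidemic started from $[n]$, let $\tau_n$ be the extinction time and $X^{(n)}_t=n^{-1/2}|\xi_{t\sqrt n}|$. Let $\mathcal Q_n$ be the conditional law of $(X^{(n)},\tau_n/\sqrt n)$ given $G$. Paths are indexed by $t\in(0,\infty)$ and carry the Skorokhod topology, and laws carry the weak topology.

\begin{theo}[Scaling limit in the critical window]\label{theo:main}
There is $d_0$ such that, for every $d\ge d_0$, there exist constants $\kappa,\rho,b,\sigma\in(0,\infty)$ and real random variables $Z_n=Z_n(G)$ with the following property. For every $a\in\mathbb R$, if $\lambda=\lambda_c+a/\sqrt n$, then:
\[
(Z_n,\mathcal Q_n)\longrightarrow\big(Z,\ \mathcal Q(\kappa a+\rho Z)\big)\quad\text{in distribution as }n\to\infty,
\]
where $Z$ is a standard Gaussian variable.
\end{theo}

\begin{cor}[Extinction time]\label{cor:time}
Let $d\ge d_0$.
\begin{enumerate}[(i)]
\item If $\lambda=\lambda_c+a/\sqrt n$, then $\bE[\tau_n]/\sqrt n$ converges in distribution to the non-degenerate variable $e(\kappa a+\rho Z)$, where, with $U(y)=(2\alpha y-by^2)/\sigma^2$:
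\[
e(\alpha)=\frac2{\sigma^2}\int_0^\infty\frac{dy}y\int_0^y\mathrm e^{U(y)-U(z)}\,dz .
\]
\item If $\sqrt n(\lambda-\lambda_c)$ tends to $-\infty$ (resp.\ $+\infty$), then $\tau_n/\sqrt n$ tends to $0$ (resp.\ $\infty$) in probability.
\end{enumerate}
\end{cor}

\begin{proof}
Monotonicity gives $\bP(\tau_n>kt)\le\bP(\tau_n>t)^k$, so convergence of the conditional law implies convergence of the conditional mean. The formula $\EE\tau=e(\alpha)$ is the usual one in terms of scale function and speed measure. The function $e$ is strictly increasing and tends to $0$ at $-\infty$. The generator of \eqref{eq:sde} maps $\mathrm e^{-x}$ to $x\mathrm e^{-x}(bx+\sigma^2/2-\alpha)$, whose supremum tends to $0$ as $\alpha\to\infty$. Hence $\PP(\tau\le t)\le\EE\,\mathrm e^{-X_t}\to0$ as $\alpha\to\infty$. Point (ii) follows by monotonicity in $\lambda$.
\end{proof}

\begin{rem}[Origin of the Gaussian term]
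The empirical mean degree, and the frequency of any other local pattern, fluctuate on the scale $n^{-1/2}$. They shift the threshold of the sampled network by an amount comparable to the width of the window. For SIR epidemics the window has width $n^{-1/3}$, and such a shift is invisible.
\end{rem}

\begin{rem}[Weak survival on the tree]
Lemma~\ref{lem:green} bounds the mean time during which the root of the Galton--Watson tree is infected by the smallest solution of $z=\exp(5\lambda^2dz)$. So the epidemic dies out locally if $\lambda\le(5\mathrm ed)^{-1/2}$. As $\lambda_c\le1/(d-1)$ by \cite{NNS}, there is a phase of global survival with local extinction for every $d\ge16$.
\end{rem}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

Let $\delta>0$ and $N=n^\delta$. We write $x\preceq y$ if $x\le N^Cy$ for large $n$, and $x=\tO(y)$ if $|x|\preceq y$. The finitely many exponents $C$ which occur depend neither on $\delta$ nor on $d$. We choose $\delta$ last, so small that all the factors $N^C$ are below $n^{10^{-6}}$, and then take $d\ge d_0(\delta)$. Unless stated otherwise, $\lambda=\lambda_c+a/\sqrt n$.

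\subsection{Estimates on the network}

The first proposition is proved in Appendix~\ref{app:network}. Point (iii) says that no vertex is much more dangerous than an average one.

\begin{prop}\label{prop:network}
For $d\ge d_0(\delta)$ there is a deterministic $t_0\in[1,\log n]$ such that whp, for all $\lambda\in\Lambda$:
\begin{enumerate}[(i)]
\item the degrees are at most $7\log n$, there are at most $dn$ edges, $|V|\ge n/2$, and $H_t(x)$ is negligible uniformly in $x\notin V$ and $t\ge N$;
\item $\bP(\xi^x_{t_0}=\{y\})\ge1/(Nn)$ for all $x,y\in V$;
\item $\chi_t\le N\big(1+\frac1n\sum_z\int_0^tH_u(z)\,du\big)$ for all $t\le\infty$;
\item $p_N(x,y)\le N\chi_{N+1}/n$ for all $x,y$.
\end{enumerate}
\end{prop}

Consider the epidemic started from one vertex. A vertex is \emph{open} at time $t$ if it has been infected by then, and \emph{seen} if it is open or has an open neighbor. The \emph{history} up to time $t$ consists of the edges incident to open vertices and of the trajectory, up to relabelling. Let $\cN_t$ be the number of jumps plus the number of seen vertices. An \emph{$M$-local functional} is a finite sum $\varphi=\sum_j\phi_j\ind_{\{\cN_{t_j}\le M\}}$, where $t_j\le\infty$ and $\phi_j$ is a bounded function of the history up to time $t_j$. Its \emph{size} is $\sum_j\sup|\phi_j|$. We set:
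\[
S(\varphi)=\frac1n\sum_{x\in[n]}\bE\,\varphi(\xi^x).
\]
The second proposition is proved in Appendix~\ref{app:local}.

\begin{prop}\label{prop:local}
Let $\lambda\in\Lambda$, $M\le n^{1/5}$, and let $\varphi$ be $M$-local of size at most $1$. There is $v(\varphi)=O(M^2)$, not depending on $n$, such that:
\begin{gather*}
\EE S(\varphi)=\EE^\lambda\varphi+O(M^2/n),\qquad n\Var S(\varphi)=v(\varphi)+O(M^4/n),\\
\EE\exp\big(\mathrm i\theta\sqrt n\,(S(\varphi)-\EE^\lambda\varphi)\big)=\mathrm e^{-\theta^2v(\varphi)/2}+O\big((1+|\theta|^3)M^4/\sqrt n\big).
\end{gather*}
Moreover $|\EE^\lambda\varphi-\EE^{\lambda'}\varphi|=O(M|\lambda-\lambda'|)$ for $\lambda'\in\Lambda$.
\end{prop}

In particular $\sqrt{v}$ is a seminorm, and inside the window $S(\varphi)=\EE^{\lambda_c}\varphi+O(M/\sqrt n)$ in $L^2$.

\begin{lem}\label{lem:tails}
Suppose that $G$ is as in Proposition~\ref{prop:network} and $\lambda\in\Lambda$.
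\begin{enumerate}[(i)]
\item For every $t\le\infty$ and every starting vertex, $\cN_t\le N\chi_t^2$ outside an event of negligible probability. By duality, the same bound holds for the number of $x$ such that a given $y$ belongs to $\xi^x_t$.
\item If $H_u(x)\preceq1$ for all $x$ and $u\le t$, then for $1\le k\le200$:
\[
\bE|\xi^A_t|^k\preceq|A|(|A|+t)^{k-1},\qquad \big\||\xi^A_t|-H_t(A)\big\|_{L^k}\preceq\sqrt{(1+t)(|A|+t)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The total jump rate is at most $|\xi_u|\log n$. Let $I_u=\int_0^u|\xi_w|\,dw$. The martingale $I_u+\int_0^{t-u}H_w(\xi_u)\,dw$ starts below $\chi_t$ and ends at $I_t$. By additivity its jumps are at most $\chi_t$, so its bracket is at most $\chi_t^2I_t\log n$. The exponential supermartingale with parameter $\theta=1/(2\chi_t^2\log n)$ gives $\bE\,\mathrm e^{\theta I_t/2}\le2$. The number of jumps has compensator at most $I_t\log n$, and the degrees are at most $7\log n$. This proves (i).

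For (ii), the martingale $M_u=H_{t-u}(\xi^A_u)\preceq|\xi^A_u|$ has jumps $\tO(1)$. Thus $\frac d{du}\bE M_u^k\preceq\bE|\xi_u^A|^{k-1}$ for $k\ge2$, and the first bound follows by induction. The second follows from the Burkholder--Rosenthal inequality.
\end{proof}

\subsection{The critical epidemic on the tree}

\begin{lem}\label{lem:tree}
\begin{enumerate}[(i)]
\item $\EE^{\lambda_c}|\xi_t|\le1+2t$ for all $t$.
\item $\PP^{\lambda_c}(\cN_\infty>M)\ge M^{-2}$ for all large integers $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B_t$ be the number of vertices which have never been infected and whose parent is infected at time $t$. Each receives an arrow before its parent recovers with probability $\lambda/(1+\lambda)$. It then starts, in its own subtree, an independent copy of the tree and of the epidemic. So the epidemic survives with positive probability if $\lambda\,\EE^\lambda B_t>1+\lambda$. This condition is open in $\lambda$ by Fatou's lemma, so it fails at $\lambda_c$. Since $\lambda\,\EE^\lambda B_t$ is the derivative of the mean number of open vertices, (i) follows.

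Let $\vartheta(M)=\PP^\lambda(\cN_\infty>M)$. We claim that for large $M$, uniformly in $\lambda\in\Lambda$:
\begin{equation}\label{eq:criterion}
\vartheta(M)\le M^{-2}\quad\Longrightarrow\quad\vartheta(M^3)\le M^{-6}.
\end{equation}
Take $n=M^{20}$. By Proposition~\ref{prop:local}, there is a graph as in Proposition~\ref{prop:network} on which the averages over the starting vertex of $\bP(\cN_\infty>M)$ and $\bP(\cN_\infty>M^3)$ are within $O(M^{-7})$ of $\vartheta(M)$ and $\vartheta(M^3)$. Stop the epidemic started from $z$ when $\cN$ exceeds $M$. The mean occupation time until then is the mean number of recoveries, so it is at most $M$. At most $M+1$ vertices are then infected. Hence:
\[
\int_0^\infty H_u(z)\,du\le M+(M+1)\,\bP(\cN_\infty>M)\,\chi_\infty .
\]
Proposition~\ref{prop:network}(iii) yields $\chi_\infty\le N(1+M+4\chi_\infty/M)$. As $\chi_\infty$ is finite, $\chi_\infty\le4NM$. By Lemma~\ref{lem:tails}(i), $\bP(\cN_\infty>M^3)$ is negligible, which proves \eqref{eq:criterion}.

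If $\vartheta(M)<M^{-2}$ at $\lambda_c$ for one large $M$, the same holds for some $\lambda>\lambda_c$ by continuity. Iterating \eqref{eq:criterion} shows that the epidemic with this rate dies out, a contradiction.
\end{proof}

\subsection{Regeneration and loss of memory}\label{sec:memory}

All the statements of this section hold whp. We start with a rough bound:
\begin{equation}\label{eq:rough}
\chi_t\le5Nt^2\quad\text{for all integers }1\le t\le n^{1/50}.
\end{equation}
Let $M=n^{1/10}$ and $I_t=\int_0^t|\xi_u|\,du$. By Proposition~\ref{prop:local}, Lemma~\ref{lem:tree}(i) and a union bound, $S(I_t\ind_{\{\cN_t\le M\}})\le t+t^2+1$ for all these $t$. We argue by induction, starting from $\chi_0=1$. Since $H_u(x)\le n^{14/d}$ for $u\le1$, we have $\chi_t\le N\chi_{t-1}\le5N^2t^2$. By Lemma~\ref{lem:tails}(i), the indicator can then be removed at negligible cost, and Proposition~\ref{prop:network}(iii) gives \eqref{eq:rough}. In particular:
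\begin{equation}\label{eq:flat}
p_N(x,y)\preceq1/n\quad\text{for all }x,y.
\end{equation}

We now measure how far a set function is from being additive. Let $\|F\|$ be the infimum of $\max_u\sum_wK(u,w)$ over the symmetric kernels $K\ge0$ such that:
\begin{equation}\label{eq:norm}
|F(A\cup B)-F(A)-F(B)|\le K(A,B):=\sum_{u\in A,\,w\in B}K(u,w)\quad\text{for all }A,B\subset[n].
\end{equation}
The sets need not be disjoint, so $|F(y)|\le\|F\|$ and $|F(A)|\le2\|F\|\,|A|$. The cardinality has norm $1$. If $K$ is a kernel for $F$, then $(y,y')\mapsto\bE K(\xi^y_t,\xi^{y'}_t)$ is a kernel for $P_tF$. So Lemma~\ref{lem:tails}(i) gives:
\begin{equation}\label{eq:stable}
\|P_tF\|\preceq\chi_t^4\,\|F\|.
\end{equation}

The next lemma says that a fraction of the infected population restarts from isolated, uniformly distributed individuals.

\begin{lem}[Regeneration]\label{lem:split}
There is a deterministic $q\succeq1$, $q\le1$, such that for every $A\subset V$ there is a random set $\xi'\subset\xi^A_{t_0}$ satisfying, for every set function $F$:
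\[
P_{t_0}F(A)=\bE F(\xi')+q\,|A|\,\ov F+\tO\big(\|F\|\,|A|^2/n\big).
\]
\end{lem}

\begin{proof}
Let $A\ne\emptyset$ and $E_{xy}=\{\xi^x_{t_0}=\{y\}\}$. Let $Y_0$ be the set of $y$ such that $E_{xy}$ occurs for some $x\in A$. For $y\in V$ we have $\pi_y:=\sum_{x\in A}\bP(E_{xy})\ge|A|/(Nn)$. By Lemma~\ref{lem:tails}(i) and \eqref{eq:rough}, at most $N^4$ of these events occur together, except with negligible probability. Hence $\bP(y\in Y_0)\ge\pi_y/(2N^4)$.

Set $q=1/(2N^5)$, and thin $Y_0$ independently to get a set $Y$ with $\bP(y\in Y)=q|A|/n$ for all $y\in V$. By \eqref{eq:cluster}, for $y'\ne y$:
\[
\bP(y\in Y,\ y'\in\xi^A_{t_0})\le\frac{q|A|}{n\,\bP(y\in Y_0)}\,\pi_y\,\bP(y'\in\xi^A_{t_0})\le\frac{|A|}n\,\bP(y'\in\xi^A_{t_0}).
\]
Let $\xi'=\xi^A_{t_0}\setminus Y$. Removing the points of $Y$ one at a time, we get from \eqref{eq:norm}:
\[
\Big|F(\xi^A_{t_0})-F(\xi')-\sum_{y\in Y}F(y)\Big|\le\sum_{y\in Y}K\big(y,\xi^A_{t_0}\setminus\{y\}\big).
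\]
For an optimal $K$, the right-hand side has mean at most $\|F\|\,|A|\,H_{t_0}(A)/n$, and $H_{t_0}(A)\preceq|A|$.
\end{proof}

\begin{lem}\label{lem:bounded}
For $t\le n^{1/70}$ we have $\max_xH_t(x)\preceq1$ and $\ov{H_t}\succeq1$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:split} with $F=H_u$ and $A=\xi^y_t$, and average over $y$. By \eqref{eq:rough} and \eqref{eq:stable}, the error is $\tO(n^{16/50-1})$ for $t,u\le n^{1/50}-1$. Thus:
\[
\ov{H_{t+t_0+u}}\ge q\,\ov{H_t}\ \ov{H_u}-n^{-1/2}.
\]
If $\ov{H_u}\ge3/q$ for some $u\le n^{1/60}$, then from time $u$ on, $\ov{H_t}$ doubles at each step of length $t_0+u$. It exceeds $n$ after $O(\log n)$ steps, which is absurd. So $\ov{H_u}\preceq1$. By \eqref{eq:flat}, $H_{u+N}(x)\preceq\ov{H_u}$ for $x\in V$. Together with \eqref{eq:rough} for $t\le N$, this gives the upper bound for $t\le n^{1/60}$.

Suppose now that $\max_xH_u(x)\le1/2$ for some $u\le n^{1/60}$. Then $\chi_\infty\le2\chi_u\preceq n^{1/60}$, so $\bP(\cN_\infty>n^{1/10})$ is negligible for every starting vertex. This contradicts Lemma~\ref{lem:tree}(ii) and Proposition~\ref{prop:local}. Hence $\ov{H_t}\succeq\max_xH_{t+N}(x)\ge1/2$.
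\end{proof}

\begin{prop}[Loss of memory]\label{prop:memory}
There is a deterministic $T$ with $N\le T\preceq1$ such that, setting $h=H_T$ and $\langle F\rangle=\ov{P_TF}/\ov h$, we have for every set function $F$ and every $A\subset[n]$:
\[
P_TF(A)=\langle F\rangle\,h(A)+\tO\big(\|F\|\,|A|^2/n\big).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:network}(i), it is enough to consider subsets of $V$. Let $\|F\|\le1$. By Lemma~\ref{lem:bounded}, there is a deterministic $\gamma\succeq1$, $\gamma\le1/N$, such that $q|A|\,\ov{H_t}\ge2\gamma H_{t+t_0}(A)$ whenever $t+t_0\le n^{1/70}$. Let $T=t_0\lceil2\gamma^{-1}\log n\rceil$. For $t=kt_0\le T$, we construct numbers $-2\le c_k\le c_k'\le2$ and increasing set functions $\mathcal E_k$ such that:
\[
c_kH_t-\mathcal E_k\le P_tF\le c_k'H_t+\mathcal E_k,\qquad c_k'-c_k=4(1-\gamma)^k.
\]
We start with $\mathcal E_0=0$. Given step $k$, set $D=P_tF-c_kH_t$ and $D'=c_k'H_t-P_tF$. Their norms are $\tO(1)$ by \eqref{eq:stable}. One of $\ov D$, $\ov{D'}$ is at least $(c_k'-c_k)\ov{H_t}/2$, and by symmetry we may assume that it is $\ov D$. Since $D(\xi')\ge-\mathcal E_k(\xi')\ge-\mathcal E_k(\xi^A_{t_0})$, Lemma~\ref{lem:split} gives:
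\[
P_{t_0}D(A)\ge\gamma(c_k'-c_k)H_{t+t_0}(A)-\mathcal E_{k+1}(A),\qquad \mathcal E_{k+1}(A):=P_{t_0}\mathcal E_k(A)+N^C|A|^2/n .
\]
Also $P_{t_0}D'\ge-\mathcal E_{k+1}$. So we can take $c_{k+1}=c_k+\gamma(c_k'-c_k)$ and $c'_{k+1}=c'_k$.

At time $T$ we have $c_k'-c_k\le4n^{-2}$ and $\mathcal E_k(A)=N^Cn^{-1}\sum_{j<k}\bE|\xi^A_{jt_0}|^2\preceq|A|^2/n$. Hence $P_TF(A)=c_kh(A)+\tO(|A|^2/n)$. Averaging over singletons shows that $c_k=\langle F\rangle+\tO(1/n)$.
\end{proof}

We apply this to two functions. The first is $\cL|\cdot|$, for which $P_T\cL|\cdot|=\cL h$. The second is:
\[
Q(A)=\cL(h^2)(A)-2h(A)\cL h(A)=\sum_{u\in A}\Big(\big(\nabla_uh(A\setminus\{u\})\big)^2+\lambda\sum_{w\sim u}\big(\nabla_wh(A)\big)^2\Big).
\]
We have $\nabla_wh(A)=\bE|\xi^w_T\setminus\xi^A_T|$. Thus $|\nabla_wh(A\cup B)-\nabla_wh(A)|\le K_h(w,B)$, where $K_h(u,w)=\bE|\xi_T^u\cap\xi_T^w|$ has row sums $\tO(1)$. Both functions are therefore of the form:
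\begin{equation}\label{eq:form}
F(A)=\sum_{u\in A}f_u(A),\qquad f_u=\tO(1),\qquad|f_u(A\cup B)-f_u(A)|\le K(u,B),
\end{equation}
with $K$ having row and column sums $\tO(1)$. Such a function has norm $\tO(1)$, because the left-hand side of \eqref{eq:norm} is at most $K(A,B)+K(B,A)+\tO(|A\cap B|)$. With $r=\langle\cL|\cdot|\rangle$ and $\sigma_n^2=\langle Q\rangle$, we obtain:
\begin{equation}\label{eq:eigen}
\cL h(A)=r\,h(A)+\tO(|A|^2/n),\qquad P_TQ(A)=\sigma_n^2\,h(A)+\tO(|A|^2/n).
\end{equation}

Lemma~\ref{lem:split} also provides lower bounds. With $F=H_{T-t_0}$ it gives $h(A)\succeq|A|$ if $A\subset V$ and $|A|\le nN^{-C}$. By monotonicity:
\begin{equation}\label{eq:h}
|A|\preceq h(A)\preceq|A|\quad\text{for all }A\subset V.
\end{equation}
For $F\ge0$ with $\|F\|\preceq1$ and $T\le t\le2T$, it gives:
\begin{equation}\label{eq:minor}
\ov{P_tF}\ge N^{-C}\,\ov F-N^C/n .
\end{equation}
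Since $Q(y)\ge h(y)^2$, we deduce that $\sigma_n^2\succeq1$.

Finally, let $t\ge1$ be such that $|r|t\le1$ and $\max_xH_u(x)\preceq1$ for $u\le t$. By \eqref{eq:eigen} and Lemma~\ref{lem:tails}(ii), for $u\le t$ the quantities $\ov{P_uh}-\ov h$, $\ov{P_u(h\cL h)}$ and $\ov{P_{u+T}Q}-\sigma_n^2\ov h$ are all $\tO(|r|t+t^2/n)$. Dynkin's formula then yields:
\begin{equation}\label{eq:moments}
\ov{P_th}=\ov h\,(1+rt)+\tO(r^2t^2+t^2/n),\qquad \ov{P_t(h^2)}=\sigma_n^2\,\ov h\,t+\tO(1+|r|t^2+t^3/n).
\end{equation}

\subsection{Identification of the constants}

The numbers $\ov h$, $\sigma_n^2$ and $r=r(G,\lambda)$ depend on the graph. They can be read from the epidemic at times which are small powers of $n$, and at such times the graph can be replaced by the tree. Comparing different values of $n$ then forces convergence.

\begin{prop}\label{prop:constants}
There are $m,\sigma,\kappa,\rho\in(0,\infty)$ such that, in probability:
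\[
\ov h\to m,\qquad\sigma_n\to\sigma,\qquad\sqrt n\,\big(r(G,\lambda)-r(G,\lambda_c)\big)\to\kappa a,
\]
and $Z_n=\sqrt n\,r(G,\lambda_c)/\rho$ converges in distribution to a standard Gaussian variable.
\end{prop}

\begin{proof}
Let $\mathbb D_n$ be the set of powers of $2$ in $[n^{0.0001},n^{0.0004}]$. We use the following \emph{matching principle}. Let $u(t)$ be deterministic and $u_n$ random, and suppose that whp $u_n=u(t)+O(n^{-c})$ for all $t\in\mathbb D_n$. Taking $n=t^{10^4}$ shows that $u(2t)-u(t)=O(t^{-10^4c})$. So along powers of $2$ we have $u(t)=u+O(t^{-10^4c})$ for some $u$, and whp $u_n=u+O(n^{-c})$. All the estimates below hold whp.

\emph{Step 1: the mean.} By \eqref{eq:eigen} and Lemmas~\ref{lem:tails} and~\ref{lem:bounded}, $\frac d{dt}\log\ov{H_t}=r+\tO(t/n)$ for $T\le t\le n^{1/70}$. Hence $r=o(1)$, and:
\begin{equation}\label{eq:expo}
\ov{H_t}=\ov h\,\exp\big(r(t-T)+\tO(t^2/n)\big).
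\end{equation}
Let $\varphi_t=|\xi_t|\ind_{\{\cN_t\le t^3\}}$ and $m(t)=\EE^{\lambda_c}\varphi_t$. If $t$ or $t/2$ is in $\mathbb D_n$, then $\chi_t\preceq t$, so $\ov{H_t}-S(\varphi_t)$ is negligible. Proposition~\ref{prop:local} gives $\ov{H_t}=m(t)+O(n^{-0.45})$, and therefore:
\[
r=t^{-1}\log\big(m(2t)/m(t)\big)+O(n^{-0.4}),\qquad t\in\mathbb D_n .
\]
The matching principle applies, with limit $0$. Thus $r=O(n^{-0.4})$ and $\log m(2t)-\log m(t)=O(t^{-3999})$. It follows that $m(t)=m+O(t^{-3999})$ with $m>0$, and that $\ov h=m+O(n^{-0.39})$.

\emph{Step 2: the variance.} By Lemma~\ref{lem:tails}(ii), $\bE|\xi^y_t|^2=P_{t-T}(h^2)(y)+\tO(1)$. By \eqref{eq:moments} and Proposition~\ref{prop:local}, for $t\in\mathbb D_n$:
\[
\sigma_n^2=\EE^{\lambda_c}[\varphi_t^2]/(mt)+\tO(1/t).
\]
By matching, $\sigma_n^2=\sigma^2+O(n^{-10^{-5}})$ for some constant $\sigma$. It is positive because $\sigma_n^2\succeq1$.

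\emph{Step 3: the growth rate.} Let $R_t=(\varphi_{2t}-\varphi_t)/(mt)$. By \eqref{eq:expo} and Step 1:
\begin{equation}\label{eq:r}
r=S(R_t)+O(n^{-0.7}),\qquad t\in\mathbb D_n .
\end{equation}
First take $\lambda=\lambda_c$. For $n=t^{10^4}$ and $\psi=R_{2t}-R_t$, we get $\sqrt nS(\psi)=O(n^{-0.2})$. So the characteristic function of $\sqrt nS(\psi)$ at $\theta=n^{0.1}$ tends to $1$. The error in Proposition~\ref{prop:local} is $O(\theta^3t^{21}/\sqrt n)=o(1)$, hence $v(\psi)\le n^{-0.2}=t^{-2000}$ for large $t$. Consequently $\sqrt{v(R_t)}=\rho+O(t^{-1000})$ for some $\rho\ge0$. For $t=\max\mathbb D_n$ we have $\EE^{\lambda_c}R_t=O(1/n)$ by Step 1. So \eqref{eq:r} and Proposition~\ref{prop:local} show that $\sqrt n\,r(G,\lambda_c)$ converges to a centered Gaussian variable with variance $\rho^2$. They also show that:
\begin{equation}\label{eq:degenerate}
\text{if }\rho=0,\text{ then whp }\sqrt n\,r(G,\lambda_c)=O(n^{-0.1}).
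\end{equation}

The history up to time $t$ at rate $\lambda$ has density $(\lambda/\lambda_c)^B\mathrm e^{-(\lambda-\lambda_c)L}$ with respect to the history at rate $\lambda_c$. Here $B$ is the number of infections, and $L$ is the time integral of the number of edges between infected and susceptible vertices. On $\{\cN_t\le t^3\}$ this density equals $1+an^{-1/2}(B/\lambda_c-L)+O(t^{14}/n)$. Insert this in \eqref{eq:r}, and apply Proposition~\ref{prop:local} to $\varphi_t\,(B/\lambda_c-L)$. We get a deterministic function $\kappa(t)$ such that $\sqrt n(r(G,\lambda)-r(G,\lambda_c))=a\kappa(t)+O(n^{-0.2})$ for $t\in\mathbb D_n$. By matching, for some constant $\kappa$:
\begin{equation}\label{eq:kappa}
\sqrt n\,\big(r(G,\lambda)-r(G,\lambda_c)\big)=a\kappa+O(n^{-0.2}).
\end{equation}

\emph{Step 4: $\kappa$ and $\rho$ are positive.} Let $h,r,\cL$ refer to $(G,\lambda_c)$. We consider two larger systems, denoted by a superscript $+$. In the first, the rate is $\lambda_c+n^{-1/2}$. In the second, the rate is $\lambda_c$ and each missing edge is added independently with probability $n^{-3/2}$. The law of this graph has a density with respect to that of $G$ which is bounded in $L^2$. So all the previous estimates hold whp for both systems.

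The function $J=(\cL^+-\cL)h$ is non-negative and of the form \eqref{eq:form}. We claim that $\ov J\succeq n^{-1/2}$. In the first case, $J(y)=n^{-1/2}(\cL h(y)+h(y))/\lambda_c$, and the claim follows from \eqref{eq:eigen}. In the second case, each new edge $uw$ inside $V$ contributes $\lambda_c(h(w)-K_h(u,w))$ to $J(u)$. Given $G$, the sum of these contributions has mean $\succeq\sqrt n$ and variance $\tO(\sqrt n)$, which proves the claim.

Let $g(t)=\ov{P_t^+h}$, where the average is over the largest component of the larger system. By Proposition~\ref{prop:memory} and \eqref{eq:expo} for that system, $g(2T)=\mathrm e^{r^+T}g(T)+\tO(1/n)$. By \eqref{eq:eigen} and \eqref{eq:minor}, $g'\ge rg+N^{-C}n^{-1/2}$ on $[T,2T]$. Since $0\le g(T)\preceq1$, we conclude that $\sqrt n(r^+-r)\succeq1$. In the first case, \eqref{eq:kappa} gives $\kappa>0$. In the second, \eqref{eq:degenerate} applied to both graphs excludes $\rho=0$.
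\end{proof}

\subsection{Drift and variance at the critical scale}

From now on we fix a deterministic sequence of graphs which satisfy the estimates of Proposition~\ref{prop:network} and Section~\ref{sec:memory}, and such that:
\[
\alpha_n:=\sqrt n\,r\to\alpha\in\mathbb R,\qquad\ov h\to m,\qquad\sigma_n\to\sigma .
\]
We set $b_n=\sigma_n^2/(2\ov h)$ and $b=\sigma^2/(2m)$. By Proposition~\ref{prop:constants} and the continuous mapping theorem, it is enough to show that $\mathcal Q_n\to\mathcal Q(\alpha)$ along every such sequence or subsequence. The small components are healthy after time $N$, except with negligible probability, so we only consider subsets of $V$.

Let $\eps=n^{-0.1}$ and $s=\eps\sqrt n$. Let $K=\max_x\sup_{t\le T}H_t(x)\preceq1$. As long as $\max_xH_t(x)\le2K$, Equation~\eqref{eq:eigen} and Lemma~\ref{lem:tails}(ii) give $\frac d{dt}H_t(x)=\tO(n^{-1/2})$ for $T\le t\le3s$. Hence $H_t(x)\le2K$ up to time $3s$, and Lemma~\ref{lem:tails}(ii) and \eqref{eq:moments} are valid up to that time.

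When $|A|$ is of order $\sqrt n$, the error in \eqref{eq:eigen} hides the quadratic part of the drift. We recover it by duality from the following lemma.

\begin{lem}[Poisson approximation]\label{lem:poisson}
For $A,B\subset V$ with $|A|\le n^{2/3}$:
\[
\bP(\xi^A_{3T}\cap B=\emptyset)=\exp\Big(-\frac{h(A)h(B)}{n\ov h}\Big)+\tO\Big(\frac{|A|^{1/2}|B|}n+\frac{|A||B|^2}{n^2}\Big).
\]
\end{lem}

\begin{proof}
The function $F(D)=\bP(D\cap\xi^B_T\ne\emptyset)$ admits the kernel $\bP(y,y'\in\xi^B_T)$. So $\|F\|\preceq|B|^2/n$, by \eqref{eq:flat} and Lemma~\ref{lem:tails}(i). By duality $\langle F\rangle=H_{2T}(B)/(n\ov h)$. Let $\eta=\xi^B_{2T}$. Proposition~\ref{prop:memory} and \eqref{eq:eigen} give:
\begin{equation}\label{eq:rank}
\bP(D\cap\eta\ne\emptyset)=P_TF(D)=\frac{h(D)h(B)}{n\ov h}+\tO\Big(\frac{|D|^2|B|^2}{n^2}+\frac{|D||B|}{n^{3/2}}\Big).
\end{equation}

The probability to be estimated is $\bP(\xi^A_T\cap\eta=\emptyset)$, with $\eta$ independent of $\xi^A_T$. Split $\xi^A_T$ into classes $D_i$, two points being in the same class when they have the same ancestors in $A$. By Lemma~\ref{lem:tails}(i), $\bE\sum_i|D_i|^2\preceq|A|$. If $y,y'$ are in different classes, some $x\in A$ is an ancestor of exactly one of them. By \eqref{eq:cluster} and \eqref{eq:flat}:
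\begin{equation}\label{eq:classes}
\bP(y\text{ and }y'\text{ are in different classes})\preceq|A|^2/n^2 .
\end{equation}

Since $|\eta\cap D|-\ind_{\{\eta\cap D\ne\emptyset\}}$ is increasing in $\eta$, Harris' inequality gives, as in \cite{New}, for fixed disjoint sets $D_i$:
\[
0\le\bP\Big(\eta\cap\bigcup_iD_i=\emptyset\Big)-\prod_i\bP(\eta\cap D_i=\emptyset)\le\sum_{i<j}\ \sum_{y\in D_i,\,y'\in D_j}\Cov(\ind_{\{y\in\eta\}},\ind_{\{y'\in\eta\}}).
\]
The covariances are non-negative and their total is $\Var|\eta|\preceq|B|$. By \eqref{eq:classes}, the right-hand side has mean $\tO(|A|^2|B|/n^2)$. By \eqref{eq:rank}, the product equals $\exp(-h(B)\sum_ih(D_i)/(n\ov h))$, up to a mean error $\tO(|A||B|^2n^{-2}+|A||B|n^{-3/2})$.

Using \eqref{eq:classes} and the kernel $K_h$, we get $\bE|\sum_ih(D_i)-h(\xi^A_T)|\preceq|A|^2/n$. Finally, Dynkin's formula and \eqref{eq:eigen} give $\bE|h(\xi^A_T)-h(A)|\preceq|A|^{1/2}$. Since $|A|^2/n\le|A|^{1/2}$, the lemma follows.
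\end{proof}

\begin{prop}[One step]\label{prop:step}
Let $x=h(A)/\sqrt n$ and $\Delta=(h(\xi^A_s)-h(A))/\sqrt n$. Uniformly over the sets $A\subset V$ with $x\le n^{0.002}$:
\[
\bE\Delta=\eps\,(\alpha_nx-b_nx^2)+o(\eps),\qquad\bE\Delta^2=\eps\,\sigma_n^2x+o(\eps),\qquad\bE|\Delta|^3=o(\eps).
\]
Moreover, for $s\le t\le2s$, we have $\bP\big(\big|\,|\xi^A_t|/\sqrt n-x\big|>n^{-0.01}\big)\le n^{-7}$.
\end{prop}

\begin{proof}
By duality, $\bE h(\xi^A_s)=\bE|\xi^A_{s+T}|$ is the sum over $y\in V$ of the probability that $\xi^A_{3T}$ meets an independent copy of $\xi^y_{s-2T}$. Let $Y_y=h(\xi^y_{s-2T})$. Lemmas~\ref{lem:poisson} and~\ref{lem:tails}(ii) give:
\[
\bE h(\xi^A_s)=\sum_{y\in V}\bE\Big[1-\exp\Big(-\frac{x\,Y_y}{\sqrt n\,\ov h}\Big)\Big]+\tO\big(|A|^{1/2}+|A|s/n\big).
\]
We expand the exponential to second order. The first two moments of $Y_y$ are given by \eqref{eq:moments}, and $\bE Y_y^3\preceq s^2$. Thus:
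\[
\bE\Delta=\eps\,(\alpha_nx-b_nx^2)+\tO\big((1+x)^3(\eps^2+n^{-1/4})\big).
\]

Next, write $\sqrt n\,\Delta=M+\int_0^s\cL h(\xi^A_u)\,du$, where $M$ is the terminal value of a martingale. By \eqref{eq:eigen} and Lemma~\ref{lem:tails}(ii), the integral is $\tO((1+x)^2s)$ in $L^3$. By the Burkholder--Rosenthal inequality, $M=\tO((1+x)\sqrt{\eps n})$ in $L^3$. Moreover:
\[
\bE M^2=\int_0^sP_uQ(A)\,du=\sigma_n^2\,s\,h(A)+\tO\big(|A|+(1+x)^2s^2\big).
\]
So $\bE\Delta^2-\eps\sigma_n^2x$ and $\bE|\Delta|^3$ are both $\tO((1+x)^6\eps^{3/2})=o(\eps)$.

In the same way, $H_t(A)-h(A)=\tO((1+x)^2s)$ for $s\le t\le2s$. The last statement follows from Lemma~\ref{lem:tails}(ii) with $k=200$ and Markov's inequality.
\end{proof}

\subsection{End of the proof}

\subsubsection*{Step 1: a rough bound on the survival probability}

Let $t_*=n^{0.499}$. We claim that, for all $y\in V$:
\begin{equation}\label{eq:surv}
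\bP(\xi^y_{t_*}\ne\emptyset)\preceq1/t_* .
\end{equation}
Let $M_k=h(\xi^y_{2Tk})$, and let $\nu$ be the first $k$ with $M_k\notin(0,t_*)$. For $k<\nu$, by \eqref{eq:eigen} and \eqref{eq:h}, the increment $M_{k+1}-M_k$ has conditional mean $\tO(n^{-0.001})$ and conditional second moment $\succeq M_k$. Also $M_{k+1}\preceq M_k$, except with negligible probability. The function $\phi(u)=u\log u$ satisfies:
\[
\phi(u')-\phi(u)-\phi'(u)(u'-u)\ge\frac{(u'-u)^2}{2\max(u,u')} .
\]
So the increments of $\phi(M_k)$ have conditional mean $\succeq1$ before $\nu$. Optional stopping gives:
\[
\bE\nu\preceq1+\bE M_\nu,\qquad\bE M_\nu\le h(y)+\tO(n^{-0.001})\,\bE\nu .
\]
Hence $\bE\nu\preceq1$ and $\bE M_\nu\preceq1$. Survival up to $t_*$ requires $2T\nu>t_*$ or $M_\nu\ge t_*$, and \eqref{eq:surv} follows.

\subsubsection*{Step 2: tightness}

Start from the fully infected population, and let $X_k=h(\xi_{t_*+ks})/\sqrt n$. By duality and \eqref{eq:surv}, $\bE X_0\preceq n^{0.001}$. Let $\nu$ now be the first $k$ with $X_k>n^{0.002}$. Before $\nu$, the conditional mean of $X_{k+1}-X_k$ is at most $\eps(|\alpha_n|X_k+1)$. By the maximal inequality for supermartingales, $\bP(\nu\eps\le t)\to0$ for every $t$.

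Let $u_k=\bE[X_k\ind_{\{k<\nu\}}]$. Proposition~\ref{prop:step} and Jensen's inequality give $u_{k+1}\le u_k+\eps(O(1)-bu_k^2/2)$. While $u_k$ is above a constant, $1/u_k$ thus increases by at least $\eps b/4$ at each step. Therefore $u_k=O(1+1/(k\eps))$, and $X_{\lfloor t/\eps\rfloor}$ is tight for each $t>0$.

\subsubsection*{Step 3: identification of the limit}

Proposition~\ref{prop:step} provides the hypotheses of the diffusion approximation theorem \cite[Theorem 7.4.1]{EK} on every interval $[t,\infty)$ with $t>0$. Hence $(X_{\lfloor t/\eps\rfloor})_{t>0}$ is tight, and every limit $X$ solves \eqref{eq:sde} on $(0,\infty)$.

By comparison, $X_t$ is stochastically smaller than the solution started from infinity. Conversely, for each $x>0$, \eqref{eq:h} and the bound $\nabla_wh\preceq1$ provide sets $A$ with $h(A)/\sqrt n\to x$. The epidemic started from $A$ lies below ours, and its limit is the solution started from $x$. Letting $x\to\infty$ identifies the law of $X_t$, and hence that of $X$.

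The total jump rate is $O(n)$. So, on a time interval of length $O(\sqrt n)$, whp no cell of the grid $n^{-3}\mathbb Z$ contains two jumps. We apply the last statement of Proposition~\ref{prop:step} at all the points of this grid. It shows that $X^{(n)}$ has the same limit $X$.

\subsubsection*{Step 4: the extinction time}

Let $(X,\tau')$ be a limit of $(X^{(n)},\tau_n/\sqrt n)$, with $\tau'\in[0,\infty]$. Clearly $\tau'\ge\tau$. Fix $u>0$ and $k=\lfloor u/\eps\rfloor$. By duality, Lemma~\ref{lem:poisson} and Step 2, uniformly over $A\subset V$ with $x=h(A)/\sqrt n\le1$:
\[
\bP\big(\xi^A_{3T+t_*+ks}\ne\emptyset\big)=\bE\big[1-\exp(-xX_k/\ov h)\big]+o(1).
\]
By tightness of $X_k$, this is small when $x$ is small. Hence $\tau'\le t+u$ almost surely on $\{X_t=0\}$, for all $t,u>0$. So $\tau'=\tau$, and Theorem~\ref{theo:main} is proved. \qed

\section{Summary of contributions}\label{sec:summary}

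On an Erd\H{o}s--R\'enyi network with large fixed mean degree, the mean-field equation is no longer exact, and rare regions hold the infection for a polynomial time. We have shown that the epidemic transition nevertheless has the same exponents, and the same family of scaling limits, as in a homogeneously mixing population. The network changes the threshold and the coefficients, and adds a Gaussian shift which does not vanish in the limit.

The assumption $d\ge d_0$ serves to obtain Proposition~\ref{prop:network} with a small $\delta$, and the resulting $d_0$ is very large. The proof says nothing about $d$ close to $1$, where rare regions may change the critical behavior. We have not treated non-constant graphons.

\appendix

\section{Appendix: Proof of Proposition \ref{prop:network}}\label{app:network}

\subsection{A bound on the Green function}

For the epidemic on a finite connected graph, let $\Gamma(x,y)=\int_0^\infty p_t(x,y)\,dt$. For a connected set of vertices $K$, let $\deg K$ be the sum of its degrees, and:
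\[
\cZ(K)=\sum_{W\supset K,\ W\text{ connected}}(5\lambda^2)^{|W\setminus K|}.
\]
The point of the next lemma is that each additional vertex has weight of order $\lambda^2$, rather than $\lambda$.

\begin{lem}\label{lem:green}
\begin{enumerate}[(i)]
\item On a finite tree, $\Gamma(x,y)\le\lambda^{\dist(x,y)}\cZ([x,y])$, where $[x,y]$ is the path from $x$ to $y$.
\item On a finite connected graph with a single cycle $K$, $\Gamma(x,y)\le2^{|K|}\mathrm e^{\lambda\deg K}\cZ(K)$ for $x,y\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
Root the tree at $x$, and let $T_v$ be the subtree of descendants of $v$. Let $\varsigma_v$ be the first recovery time $t$ of $v$ such that the cluster of $\{v\}\times[0,t)$ in $T_v$ does not meet $\{v\}\times[t,\infty)$. We call this cluster the \emph{excursion} of $v$. Let $L_v(y)$ be the mean time that it spends at $y$, and $M_v=\sum_{y\in T_v}L_v(y)^2$. Then $L_v(v)=\bE\varsigma_v$, and $L_v(y)$ dominates the Green function of $T_v$ between $v$ and $y$.

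Let $i$ be a child of $v$. A \emph{bridge} is an infection path which enters $T_i$ by an arrow from $v$, stays in $T_i$, and leaves by an arrow to $v$. We construct two queues, both started empty, whose busy periods cover the time intervals of all the bridges.

\emph{First queue.} At the first arrow from $v$ to $i$, explore the excursion of $i$ starting at that time, and declare the queue busy for the corresponding duration $\varsigma_i$. Then resample all the marks and arrows issued from the explored set. Repeat with the first arrow from $v$ to $i$ after the busy period, and so on. Thanks to the resampling, the successive excursions $\cC_1,\cC_2,\dots$ are independent and identically distributed, up to time shifts.

At each point of $\cC_1\cup\dots\cup\cC_k$, the first excursion containing this point used the original marks and arrows. So this union is stable under the original infection paths in $T_i$. It therefore contains all those which enter $T_i$ during the first $k$ busy periods. As it meets the time line of $i$ only during these periods, no bridge covers an idle time. The queue is idle a fraction $1/(1+\lambda L_i(i))$ of the time.

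\emph{Second queue.} At every arrow from $v$ to $i$, explore the cluster of its tip in $T_i$, and resample as before. This arrow brings a customer, who stays until the last arrow from this cluster to $v$, and leaves at once if there is none. We obtain a queue with Poisson arrivals, independent service times and infinitely many servers. As above, no bridge covers an idle time. The mean service time is at most $\lambda\int t\,p_t(i,i)\,dt$, where $p_t$ refers to $T_i$. Since $t\,p_t\le\int_0^tp_up_{t-u}\,du$, it is at most $\lambda M_i$. The idle fraction is thus at least $\exp(-\lambda^2M_i)$.

Let $z_i=\lambda^2M_i$ and $g_i=\min(1+\sqrt{z_i},\mathrm e^{z_i})$. One of the two queues has idle fraction at least $1/g_i$. Choose one queue for each child. These queues are independent of each other and of the recovery marks at $v$, and their idle periods are exponential. So the recovery times of $v$ at which all the queues are idle form a renewal process, whose rate is the product of the idle fractions. The first renewal is at least $\varsigma_v$. Hence:
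\[
L_v(v)\le\prod_jg_j .
\]
For $y\in T_i$, use the first queue for $i$. Its excursions produce time at $y$ at the rate $\lambda L_i(y)/(1+\lambda L_i(i))$. The renewal-reward theorem gives:
\[
L_v(y)\le\lambda L_i(y)\prod_{j\ne i}g_j .
\]
Distinguishing $z_i\le1/2$ and $z_i>1/2$, we check that $g_i^2\le1+4z_i$. Consequently:
\[
M_v\le\prod_i(g_i^2+z_i)\le\prod_i(1+5\lambda^2M_i).
\]
By induction, $M_v$ is at most $\cZ(\{v\})$ computed in $T_v$. Since $g_j\le1+5\lambda^2M_j$, iterating the bound on $L_v(y)$ along $[x,y]$ proves (i).

For (ii), attach the better queue to each tree hanging from $K$. Call $[k-1,k]$ successful if all the queues are idle at time $k-1$ and, during this interval, every vertex of $K$ has a recovery mark and emits no arrow. After a successful interval, no path started in $K$ at time $0$ visits $K$. The successes form a renewal sequence with frequency at least $\cZ(K)^{-1}2^{-|K|}\mathrm e^{-\lambda\deg K}$. The mean time of the first one is the inverse of this frequency.
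\end{proof}

\subsection{Geometry of the network}

Let $d$ be large and $R=\lfloor\frac15\log_dn\rfloor$. The following properties hold whp.
\begin{enumerate}[(G1)]
\item Every connected set $W$ satisfies $\deg W\le10d|W|+6\log n$.
\item Every ball of radius $R$ contains at most one cycle.
\item For some $c_d>0$, every set $W$ with $|W|\le c_dn$ spans at most $2|W|$ edges.
\item There are at most $dn$ edges, $|V|\ge n/2$, the other components have at most $C\log n/d$ vertices, and the diameter of $V$ is at most $\log_dn+C\log n/d$.
\end{enumerate}
For (G1), the mean number of subtrees with $k$ vertices is at most $n(\mathrm ed)^k$. Given such a tree, the probability that more than $4dk+3\log n$ other edges touch it is at most $\mathrm e^{-2dk}n^{-3}$. Property (G3) follows from the first moment bound $\sum_k(\mathrm en/k)^k(\mathrm edk/4n)^{2k}$. For (G2) see \cite{BLM}, and for (G4) see \cite[Chapter 4]{vdH} and \cite{RW}.

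We denote by $\omega$ any factor bounded by $n^{C/\log d}$ for large $n$. Let $K$ be connected with $|K|\le3\log_dn$. By (G1), $C^{|K|}\mathrm e^{C\deg K/d}\le\omega$. A connected set $W\supset K$ with $j$ additional vertices is determined by examining the edges incident to $W$ in breadth-first order, and recording which $j$ of them add a vertex. With $D=10d(|K|+j)+6\log n$, there are at most $\binom{\lfloor D\rfloor}j\le d^j\mathrm e^{D/d}$ such sets. As $5\lambda^2\le20/d^2$, we get $\cZ(K)\le\omega$.

Consider the symmetric substochastic matrix $\Pi(x,y)=\ind_{\{x\sim y\}}/\max(d,\deg x,\deg y)$. Applying (G1) to a geodesic gives:
\begin{equation}\label{eq:geo}
\lambda^{k}\le\omega\,\Pi^{k}(x,y)\quad\text{for }k=\dist(x,y)<\infty .
\end{equation}
We claim that:
\begin{equation}\label{eq:mix}
\Pi^k(x,y)=O(1/n)\quad\text{for }k\ge5\log_dn .
\end{equation}
By (G3), the edges inside a set $W$ with $|W|\le c_dn$ can be oriented with out-degrees at most $4$. The restriction of $\Pi$ to $W$ is thus $B+B^\top$, where $B$ has row sums at most $4/d$ and column sums at most $1$. Its $\ell^2$ norm is at most $4/\sqrt d$. For $f\ge0$ with $\|f\|_1\le1$, take $W=\{f+\Pi f>2/(c_dn)\}$. Outside $W$, both $f$ and $\Pi f$ have $\ell^2$ norm $O(n^{-1/2})$. Hence:
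\[
\|\Pi f\|_2\le4d^{-1/2}\|f\|_2+O(n^{-1/2}).
\]
So the rows of $\Pi^k$ have norm $O(n^{-1/2})$ for $k\ge2\log_dn$, and the Cauchy--Schwarz inequality gives \eqref{eq:mix}.

\subsection{Conclusion}

For the epidemic restricted to a ball of radius $R$, and any two of its vertices, we have:
\begin{equation}\label{eq:ball}
\Gamma(x,y)\le\omega\,\lambda^{\dist(x,y)} .
\end{equation}
If the ball is a tree, this is Lemma~\ref{lem:green}(i). Otherwise it consists of a breadth-first tree and one more edge. We cut an infection path at its first and last uses of this edge, and apply Lemma~\ref{lem:green}(i) to the outer pieces and Lemma~\ref{lem:green}(ii) to the middle one.

By \eqref{eq:geo}, the row sums of these Green functions are bounded by a common factor $\omega_0$ of type $\omega$. Submultiplicativity gives $\int t^kp_t\,dt\le k!\,\Gamma^{k+1}$. So, for the restricted epidemic:
\begin{equation}\label{eq:tail}
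\int_0^\infty\mathrm e^{t/(2\omega_0)}\,\bE|\xi^x_t|\,dt\le2\omega_0 .
\end{equation}
We will also use the bound $p_t(x,y)\le\mathrm e\int_t^{t+1}p_u(x,y)\,du$, which is valid on every graph.

Let $p^\circ_t(x,\cdot)$ refer to the epidemic started from $x$ and restricted to the vertices at distance less than $R$ from $x$. Let $k_t(x,z)=\lambda\ind_{\{\dist(x,z)=R\}}\sum_{w\sim z}p_t^\circ(x,w)$. Cutting a path when it first reaches distance $R$ gives $p\le p^\circ+k*p$, where $*$ is the convolution in space and time. Iterating:
\[
p\le\sum_{j<30}k^{*j}*p^\circ+k^{*30}*p .
\]
By \eqref{eq:tail}, the row sums of the first term at time $t$ are at most $\omega\,\mathrm e^{-t/(2\omega_0)}$. By \eqref{eq:ball}, \eqref{eq:geo} and \eqref{eq:mix}:
\[
\int_0^\infty k^{*30}_t(x,z)\,dt\le\omega\,\Pi^{30R}(x,z)\le\omega/n .
\]
Take $d$ so large that all the factors $\omega$ are below $\sqrt N$. Summing over $y$ and integrating in time proves (iii). For (iv), use also $\sum_z\sup_{u\le N}p_u(z,y)\le\mathrm e\,\chi_{N+1}$. If $x\notin V$, then $k_t(x,\cdot)=0$ by (G4), and (i) follows.

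It remains to prove (ii). Suppose that only $u$ is infected, and let $w\sim u$. With probability at least $C^{-1}\lambda\,\mathrm e^{-\lambda(\deg u+\deg w)}$, the only events at $u$ and $w$ during the next unit of time are an arrow from $u$ to $w$ followed by a recovery at $u$. Then only $w$ is infected. By (G1), applied to a connected set of $\lceil\log n/d\rceil$ vertices containing $x$, there is a vertex $x'$ of degree at most $16d$ within distance $\log n/d$ of $x$. Let $t_0=\lceil\log_dn+C\log n/d\rceil$. We move the infection along geodesics from $x$ to $x'$ and from $x'$ to $y$, and let it wait at $x'$ so that the total time is $t_0$. By (G1) and (G4), this has probability at least $d^{-t_0}/\omega\ge1/(Nn)$. \qed

\section{Appendix: Proof of Proposition \ref{prop:local}}\label{app:local}

An \emph{exploration} runs the epidemic from a uniform vertex, reveals the neighbors of each vertex when it is opened, and stops when $\cN$ exceeds $M$. It opens at most $M+1$ vertices, and the number of vertices that it sees is $O(M)$ in every $L^k$. Given what was revealed earlier, it meets the set $U$ of previously seen vertices with probability $O(M|U|/n)$.

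\paragraph{Mean and variance.}
The moment $\EE S(\varphi)^k$, for $k=1,2$, is an expectation over $k$ explorations of the same graph. After expanding $\varphi$, it is a sum over the possible types of the revealed graph, marked with its starting points and its open vertices. Consider a type with $j\le kM$ vertices, $l$ edges and $o$ open vertices. Its probability depends on $n$ only through the factor:
\[
n^{-k}\,\frac{n!}{(n-j)!}\,\Big(\frac dn\Big)^l\Big(1-\frac dn\Big)^{on-o(o+1)/2-l}.
\]
The integer $c=k-j+l$ counts the coincidences with previously seen vertices. So the types with $c\ge1$ have total probability $O(M^2/n)$, and those with $c\ge2$ have total probability $O(M^4/n^2)$. For $c\le1$, the factor equals $d^l\mathrm e^{-do}n^{-c}(1+w/n+O(M^4/n^2))$, where $w=O(M^2)$ does not depend on $n$. The types with $c=0$ are forests of $k$ disjoint trees. Hence:
\[
\EE S(\varphi)^k=(\EE^\lambda\varphi)^k+w_k/n+O(M^4/n^2),
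\]
with $w_k=O(M^2)$ independent of $n$. This gives the first two statements.

\paragraph{Normal approximation.}
We use Stein's method with two successive resamplings, in the spirit of \cite{BKR}. Let $W=\sqrt n(S(\varphi)-\EE S(\varphi))$. Run an exploration of $G$, and let $f$ be the resulting value of $\varphi-\EE S(\varphi)$. Let $G'$ be obtained by resampling all the pairs which contain an opened vertex. It has the law of $G$ and is independent of $f$.

Run a second exploration in both $G$ and $G'$, with the same starting point, marks and arrows. Let $D$ be the value of $\varphi$ in $G$ minus its value in $G'$. Let $G''$ be obtained by resampling all the pairs which contain a vertex opened so far. It has the law of $G$ and is independent of $(f,D)$. Let $W'$ and $W''$ be the values of $W$ for $G'$ and $G''$.

The difference $W-W'$ is $\sqrt n$ times the conditional mean of $D$ given $(G,G',f)$. Both $W-W'$ and $W'-W''$ can be represented in the same way by a third exploration. An exploration which avoids the previously seen vertices is the same in all the graphs. The second and the third both fail to do so with probability $O(M^4/n^2)$. Therefore:
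\[
\EE(W-W')^2=O(M^4/n),\qquad\EE\big[|D|\,|W'-W''|\big]=O(M^4/n^{3/2}).
\]
For $g(w)=\mathrm e^{\mathrm i\theta w}$ we have $\EE[fg(W')]=0$. Taylor's formula then gives:
\begin{align*}
\EE[Wg(W)]&=\sqrt n\,\EE\big[f\,(g(W)-g(W'))\big]=n\,\EE[fD\,g'(W')]+O(\theta^2M^4/\sqrt n)\\
&=n\,\EE[fD]\ \EE g'(W'')+O(\theta^2M^4/\sqrt n).
\end{align*}
Here $n\EE[fD]=\Var W$. So $\Phi(\theta)=\EE\,\mathrm e^{\mathrm i\theta W}$ satisfies $\Phi'=-\theta\,(\Var W)\,\Phi+O(\theta^2M^4/\sqrt n)$. Integrating this equation, and inserting the estimates on the mean and the variance, proves the third statement.

\paragraph{Dependence on $\lambda$.}
Changing $\lambda$ into $\lambda'$ multiplies each jump rate by $1+O(|\lambda-\lambda'|)$. The two epidemics can thus be coupled so that each jump separates them with probability $O(|\lambda-\lambda'|)$. Since $\varphi$ depends on at most $M+1$ jumps, the last statement follows. \qed

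\end{document}
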